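# THE THRESHOLD FOR SOLITON TUNNELING

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a slow $\phi^4$ kink scattering off a weak repulsive barrier of finite width has exactly one critical velocity. Slower kinks are reflected, faster ones are transmitted, and the critical kink stays on top of the barrier forever. The critical energy equals that of the unstable static kink, and the collision is elastic, up to errors exponentially small in the inverse square root of the barrier height. These statements hold for the full field equation and for all later times. The threshold lies strictly below the barrier seen by a rigid kink, so the soliton does gain from being an extended object.

---

A soliton that models a particle has a size and can radiate, and both properties matter when it meets a barrier. By changing shape it might cross with less energy than a rigid body needs. By radiating or vibrating it might fail to cross with more. The outcome might even alternate as the velocity is raised, as it does for attractive impurities [1].

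Kälbermann [2] simulated a $\phi^4$ kink hitting a finite width barrier. He saw an abrupt change from reflection to transmission and no sub-barrier tunneling. González et al. [3] found sub-barrier escape for a kink that starts inside a well, but not for one that arrives from outside. Later authors estimated the critical velocity by equating the incoming energy to that of a static soliton on top of the barrier [4–7]. This rule assumes that the collision is elastic. It agrees very well with simulations for barriers with a single maximum [6].

The rigorous results known to us stop short of the threshold. Stuart [8] and Mashkin [9] followed perturbed sine-Gordon kinks for finite times, with errors that are powers of the small parameter. Bambusi and Maspero [10] showed that a Schrödinger soliton in a weak potential keeps its mechanical energy for times that are arbitrary inverse powers of that parameter. Muñoz [11] proved reflection and transmission for all times in slowly varying KdV and Schrödinger models, with power errors and away from the threshold. Gomide et al. [12] established a critical velocity for an attractive defect in a finite dimensional reduction. Moroni and Plaza [13] proved that the static sine-Gordon kink on a repulsive $\delta$ function is unstable.

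Here we determine the outcome of the collision with a weak barrier, including velocities arbitrarily close to the threshold. After rescaling, the model of [2] is

$$
\mathcal L=\tfrac12\phi_t^2-\tfrac12\phi_x^2-\Lambda W(\phi),\qquad W=\tfrac12(1-\phi^2)^2,\qquad \Lambda=1+\epsilon U(x). \tag{1}
$$

We assume that $U$ is even and nonincreasing for $x>0$, that $\int U>0$, and that $0\le U\le Ce^{-\beta|x|}$ with $0<\beta\le1$. This covers the $\cosh^{-2}$ barriers of [2], of any fixed width. It also covers square barriers, for which $U'$ is read as a measure.

The field equation is $\phi_{tt}+F(\phi)=0$, where $F(\phi)=-\phi_{xx}+\Lambda W'(\phi)$. It conserves

$$
E=\tfrac12\|\phi_t\|^2+V[\phi],\qquad V[\phi]=\int\tfrac12\phi_x^2+\Lambda W(\phi).
$$

We write $\|\cdot\|$ for the $L^2$ norm of a function and for the $H^1\times L^2$ norm of a pair $\vec\phi=(\phi,\phi_t)$, and we put $\langle f,h\rangle=\int fh$.

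The free kink $K=\tanh x$ has mass $M=4/3$. The moving kink $K(\gamma(x-vt))$, with $\gamma=(1-v^2)^{-1/2}$, has energy $M\gamma$. We denote by $\vec K_{v,Y}$ its Cauchy data when its center is at $Y$. We use two standard facts. The equation is globally well posed in $(K+H^1)\times L^2$. The operator $L=-\partial_x^2+W''(K)$ has spectrum $\{0,3\}\cup[4,\infty)$, and its kernel is spanned by $K'$. The integral identities below extend to finite energy solutions by smoothing in $x$.

A rigid kink at $X$ sees the potential $\epsilon B(X)$, where $B(X)=\int U(x)W(K(x-X))\,dx$. For $X>0$,

$$
B'(X)=\int_0^\infty U'(x)\big[W(K(x-X))-W(K(x+X))\big]dx<0,\qquad B''(0)=-\int U'\,W(K)_x<0. \tag{2}
$$

There are thus two candidates for the top of the barrier,

$$
E_{\rm rigid}=M+\epsilon B(0),\qquad E_*=\inf\{V[\phi]:\ \phi\in K+H^1,\ \phi(0)=0\}.
$$

Our first statement is elementary. It makes precise the energy argument used in [4–7].

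**Theorem 1.** *For every $\epsilon>0$ the infimum $E_*$ is attained at an odd increasing static solution $S$, and $M<E_*<E_{\rm rigid}$. If a solution has $E<E_*$, then $\phi(t,0)$ never vanishes, so the kink never crosses. Every translate of $S$ has $V\le E_*$, so energy conservation alone gives no higher threshold. As $\epsilon\to0$,*

$$
\|S-K\|_{H^2}=O(\epsilon),\qquad E_*=E_{\rm rigid}-\Gamma\epsilon^2+O(\epsilon^3),\qquad \Gamma=\tfrac12\langle UW'(K),L^{-1}UW'(K)\rangle>0. \tag{3}
$$

The velocity that corresponds to $E_*$ is

$$
v_*=\sqrt{1-M^2/E_*^2},\qquad v_*^2=2\epsilon B(0)/M+O(\epsilon^2).
$$

We consider kinetic energies within an arbitrary fixed factor of the barrier height. Put $\mu=\sqrt\epsilon$, fix any $A$ with $A^{-2}<2B(0)/M<A^2$, and let $I=[\mu/A,A\mu]$ and $\omega=\beta\mu/(2A)$. The main result is the following.

**Theorem 2.** *There are $c,\epsilon_0>0$, depending only on $U$, $\beta$ and $A$, such that the following holds for $\epsilon<\epsilon_0$. For each $v\in I$ there is a unique solution $\phi^v$ with $\|\vec\phi^v(t)-\vec K_{v,vt}\|=O(e^{\omega t})$ as $t\to-\infty$. There is a velocity $v_c$ with*

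$$
0\le v_c-v_*\le e^{-c/\sqrt\epsilon} \tag{4}
$$

*such that, for all sufficiently large $t$ and a suitable $C^1$ function $Y(t)$:*

- *if $v<v_c$, the kink is reflected: $\ \|\vec\phi^v(t)-\vec K_{-v,Y(t)}\|+|\dot Y+v|\le e^{-c/\sqrt\epsilon}$;*
- *if $v>v_c$, the kink is transmitted: $\ \|\vec\phi^v(t)-\vec K_{v,Y(t)}\|+|\dot Y-v|\le e^{-c/\sqrt\epsilon}$;*
- *if $v=v_c$, the kink is trapped: $\ \|\vec\phi^v(t)-(S,0)\|\le e^{-c/\sqrt\epsilon}$.*

In particular $I$ contains no resonance windows, however narrow. By (3) and (4), there is a range of energies of width $\Gamma\epsilon^2+O(\epsilon^3)$ in which the kink is transmitted although a rigid kink would be turned back. This is the high jumper effect that was suggested in [2] but not seen there. For example, if $U=\cosh^{-2}x$, the identity $L(KK')=6KK'^2$ gives

$$
\frac{M}{\sqrt{1-v_c^2}}=\frac43+\frac{8}{15}\epsilon-\frac{16}{315}\epsilon^2+O(\epsilon^3),\qquad E_{\rm rigid}=\frac43+\frac{8}{15}\epsilon .
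$$

**Proof of Theorem 1.** The two half lines decouple. On $x>0$, replacing $\phi$ by $\min(|\phi|,1)$ does not raise $V$, and then $W(\phi)\ge\frac12(1-\phi)^2$. Weak compactness gives a minimizer with $0\le S\le1$. It satisfies $S''=\Lambda W'(S)\le0$, so it is increasing, and its odd extension is a static solution.

Bogomolny's identity reads

$$
V[S]=M+\tfrac12\|S'-1+S^2\|^2+\epsilon\int UW(S). \tag{5}
$$

Hence $E_*>M$. Also $E_*<V[K]=E_{\rm rigid}$, because $K$ does not solve the static equation. The statement on crossing follows from $V\le E$. The statement on translates follows from the first formula in (2), with $S$ in place of $K$.

Put $f=S-K$. By (5), $\|f'+(S+K)f\|=O(\mu)$. Since $f(0)=0$ and $S+K\ge K$ for $x>0$, integration gives $\|f\|_{H^1}=O(\mu)$. The operator $L$ is invertible on odd functions. For small $\epsilon$, and odd $f_1,f_2$ that are small in $H^1$, we therefore have

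$$
\|f_1-f_2\|_{H^2}\le C\|F(K+f_1)-F(K+f_2)\|. \tag{6}
$$

Thus $\|f\|_{H^2}=O(\epsilon)$, and then $f=-\epsilon L^{-1}UW'(K)+O(\epsilon^2)$. Expanding $V[K+f]$ gives (3). ∎

**Proof of Theorem 2.** Constants $c,C$ do not depend on $\epsilon$ or on $v\in I$. A quantity is called *negligible* if it is at most $e^{-c/\mu}$ for some $c>0$ and all small $\epsilon$. We shall use time reversal and the symmetry $\phi\to-\phi(t,-x)$. The division into an incoming solution, an approximate collision and an outgoing stability estimate follows [11].

*Step 1. An approximate solution.* Fix $v\in I$ and put $E=M\gamma$ and $k=K(\gamma(\cdot-X))$. We look for profiles $\Phi(X)=k+\eta(X)$, and let energy conservation define their squared speed:

$$
g(X)=\frac{2(E-V[\Phi])}{\langle\Phi_X,\Phi_X\rangle}. \tag{7}
$$

We claim that $\eta$ can be chosen so that $g$ is even, $\Phi(0)$ is odd, and, with $r=e^{-c_0/\mu}$ for some $c_0>0$,

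$$
\|g\Phi_{XX}+\tfrac12g'\Phi_X+F(\Phi)\|\le re^{-\beta|X|}, \tag{8}
$$

$$
\|\eta\|_{H^2}=O(\epsilon e^{-\beta|X|}),\qquad g=v^2-\frac{2\epsilon}{M}B(X)+O(\epsilon^2e^{-\beta|X|}). \tag{9}
$$

The bounds (9) also hold for the first two derivatives in $X$.

We iterate on shrinking complex strips, a device we take from Neishtadt [14]. Only analyticity in $X$ is needed, so $U$ may be rough. Let $p=K'(\cdot-X)$, and let $L_X$ be the translate of $L$. For real $X$ the problem

$$
L_X\eta-bp=f,\qquad\langle\eta,p\rangle=0
$$

has a unique solution $(\eta,b)=G_Xf$, with $\|\eta\|_{H^2}+|b|\le C\|f\|$. By a Neumann series, $G_X$ is bounded and holomorphic in a fixed strip $|\mathrm{Im}X|<s_0$. Let $\|\cdot\|_s$ be the supremum over $|\mathrm{Im}X|<s$ of the relevant norm multiplied by $e^{\beta|\mathrm{Re}X|}$. With $g$ given by (7), define $R$ and $N$ by

$$
R=g\Phi_{XX}+b\Phi_X+F(\Phi)=L_X\eta-bp+N .
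$$

Start from $(\eta_0,b_0)=0$. The equation and the energy of the free moving kink give

$$
g_0=v^2-\frac{2\epsilon\int UW(k)}{M\gamma},\qquad R_0=(g_0-v^2)k_{XX}+\epsilon UW'(k),\qquad \|R_0\|_{s_0}\le C\epsilon .
$$

At fixed $X$, $N$ is a function of $(b,\eta,\eta_X,\eta_{XX})$. Consider the convex set

$$
|b|+\|\eta\|_{H^2}\le C_1\epsilon,\qquad\|\eta_X\|\le C_1\mu,\qquad\|\eta_{XX}\|\le2C_1, \tag{10}
$$

where the constant $C_1$ satisfies $C_1\epsilon\ge2\sup\|G_X\|\,\|R_0\|_{s_0}$. On this set $\Phi_{XX}=O(1)$ and $\Phi_X+p=O(\mu)$. The quantities $g$, $F(\Phi)$ and $F'(\Phi)-L_X$ are $O(\epsilon)$, and so are the derivatives of $g$ with respect to $\eta$ and $\eta_X$. Differences therefore obey

$$
\|\Delta N\|\le C\mu|\Delta b|+C\epsilon\big(\|\Delta\eta\|_{H^2}+\|\Delta\eta_X\|+\|\Delta\eta_{XX}\|\big).
$$

Set $(\eta_{j+1},b_{j+1})=(\eta_j,b_j)-G_XR_j$, so that $R_{j+1}=N_{j+1}-N_j$. Let $s_j=s_0-jD\mu$ with $D\ge1$. If the residual has been halved at each previous step, Cauchy's estimates give (10) on the strip $s_{j+1}$, and

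$$
\|R_{j+1}\|_{s_{j+1}}\le C(\mu+D^{-2})\|R_j\|_{s_j}.
$$

For $D$ large and fixed, the factor is at most $1/2$. After $\lfloor s_0/(2D\mu)\rfloor$ steps, $\|R\|_{s_0/2}$ is negligible and $\|\eta\|_{s_0/2}\le C_1\epsilon$. Cauchy's estimates on fixed smaller strips give (9). Differentiating (7) gives

$$
(b-\tfrac12g')\langle\Phi_X,\Phi_X\rangle=\langle R,\Phi_X\rangle,
$$

which proves (8). The iteration commutes with complex conjugation and with the map $\Phi(x;X)\to-\Phi(-x;-X)$, $b(X)\to-b(-X)$. This gives reality and the stated parities, and the claim is proved.

At $X=0$, (8) and (6) give $\|\Phi(0)-S\|_{H^2}\le C(|g(0)|+r)$. Since $S$ is a critical point of $V$, (7) yields

$$
g(0)=\big(2/M+O(\epsilon)\big)(E-E_*)+O(r^2). \tag{11}
$$

Now let $X(t)$ solve $\ddot X=\frac12g'(X)$ and $\dot X^2=g(X)$, with $X-vt\to0$ as $t\to-\infty$. Put $\psi(t)=\Phi(X(t))$. Then $\psi$ solves the field equation up to the error (8).

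By (2) and (9) there is a fixed $X_1$ such that $g\ge c\epsilon$ for $|X|\ge X_1$, and $c\epsilon X\le g'(X)\le C\epsilon X$ on $[0,X_1]$. If $g(0)>0$, then $X$ runs to $+\infty$, and $g\ge g(0)+c\epsilon X^2$ for $|X|\le X_1$. If $g(0)<0$, then $X$ turns back at a point $X_0$ with $X_0^2\ge c|g(0)|/\epsilon$, and $g\ge c\epsilon(X^2-X_0^2)$ for $|X_0|\le|X|\le X_1$. In both cases, integrating $dX/\sqrt g$ shows that the time spent in $|X|\le\ell$, for $\ell\ge1$, is at most

$$
C\mu^{-1}\big(\ell+\log_+(\epsilon/|g(0)|)\big). \tag{12}
$$

For $v=v_*$ we write $X_*$ and $\psi_*$. In this case $g(0)=O(r^2)$. For $\sqrt r\le\rho\le1\le\ell$, the time needed to go from $-\ell$ to $-\rho$ is at most

$$
C\mu^{-1}\big(\ell+\log(1/\rho)\big), \tag{13}
$$

and on arrival $\|\vec\psi_*-(S,0)\|\le C\rho$.

*Step 2. True solutions follow $\psi$.* Let $q=\Lambda W''(\psi)$ and suppose that $w_{tt}-w_{xx}+qw=f$. Define

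$$
\mathcal E=\tfrac12\int(w_t^2+w_x^2+qw^2)+\dot X\int w_tw_x+D'\epsilon\int w^2 .
$$

We have $q=W''(K(\cdot-X))+O(\epsilon)$ and $|\dot X\int w_tw_x|\le\frac14\|w_t\|^2+C\epsilon\|w_x\|^2$. Since $L_X\ge0$ and $W''\ge-2$, we also have $L_X\ge\tau(-\partial_x^2-2)$ for $0\le\tau\le1$. Taking $\tau$ to be a large multiple of $\epsilon$, and then $D'$ large, we get

$$
\mathcal E\ge\tfrac14\|w_t\|^2+\epsilon\|w\|_{H^1}^2 .
$$

Differentiation gives

$$
\dot{\mathcal E}=\int f(w_t+\dot Xw_x)+\tfrac12\int(q_t+\dot Xq_x)w^2+\ddot X\int w_tw_x+2D'\epsilon\int ww_t .
$$

Here $\ddot X=O(\epsilon)$ and

$$
q_t+\dot Xq_x=\dot X\big[\Lambda W'''(\psi)(\eta_X+\eta_x)+\epsilon U'W''(\psi)\big],
$$

so the second term of $\dot{\mathcal E}$ is $O(\mu^3\|w\|_{H^1}^2)$. Hence $|\dot{\mathcal E}|\le C\mu\mathcal E+C\|f\|\sqrt{\mathcal E}$.

Apply this to $w=\phi_1-\phi_2$, where $\phi_1$ is a solution and $\phi_2$ is either $\psi$ or another solution. As long as both stay within $\epsilon$ of $\psi$ in $H^1$, we have $\|f\|\le C\mu\sqrt{\mathcal E}+r$. Therefore

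$$
\|\vec w(t)\|\le C\mu^{-2}e^{C\mu|t-s|}\big(\|\vec w(s)\|+r\big), \tag{14}
$$

where $r$ is absent if $\phi_2$ is a solution. By continuity, a solution that is negligibly close to $\vec\psi$ at one instant stays so for a time $c/\epsilon$.

*Step 3. The incoming solution.* In this step $k=K(\gamma(x-vt))$, and $t\le t_0$, where $e^{\omega t_0}=\mu^3$. The function $w=\phi-k$ must solve

$$
w_{tt}-w_{xx}+\Lambda W''(k)w=f,\qquad f=-\epsilon UW'(k)-\Lambda(6kw^2+2w^3). \tag{15}
$$

First regard $f$ as given, and put

$$
Q=\tfrac12\|w_t+vw_x\|^2+\tfrac12\int\big(\gamma^{-2}w_x^2+W''(k)w^2\big).
$$

By the spectrum of $L$, the form $Q$ is nonnegative and controls the part of $w$ orthogonal to $k_x$. Since $\|Uk_x\|\le Ce^{\beta vt}\le C\epsilon$, the norm $\mathcal M=\sqrt Q+\epsilon\|w\|$ satisfies

$$
\|Uw\|\le C\mathcal M,\qquad c\epsilon\|\vec w\|\le\mathcal M\le C\|\vec w\|.
$$

Moreover $\dot Q=\langle f-\epsilon UW''(k)w,\,w_t+vw_x\rangle$ and $\frac{d}{dt}\|w\|\le\sqrt{2Q}$. Thus $\dot{\mathcal M}\le C\epsilon\mathcal M+C\|f\|$. Because $\epsilon\ll\omega$, a source with $\|f\|\le e^{j\omega t}$, for $j=1$ or $2$, produces a unique solution that is $O(e^{\omega t})$. This solution obeys

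$$
\|\vec w\|\le C\mu^{-3}e^{j\omega t}. \tag{16}
$$

Now $\|\epsilon UW'(k)\|\le C\epsilon e^{2\omega t}$. By (16), equation (15) defines a contraction on the set $\|\vec w\|\le C\mu^{-1}e^{2\omega t}$, with constant $O(\mu^2)$. This gives $\phi^v$. Its energy is $M\gamma$, as one sees by letting $t\to-\infty$. The same estimate at very negative times gives uniqueness.

By (9), $X-vt$ and $\dot X-v$ are $O(e^{2\omega t})$. So $\psi-k$ lies in the same set, and it solves (15) up to an error $O(re^{2\omega t})$. Also, changing $v_1$ to $v_2$ in (15), at fixed $w$ in that set, changes the equation by $O(\mu^{-1}(1+|t|)e^{2\omega t}|v_1-v_2|)$. Two more applications of (16) give

$$
\|\vec\phi^v(t_0)-\vec\psi(t_0)\|\le r,\qquad\|\vec\phi^{v_1}(t_0)-\vec\phi^{v_2}(t_0)\|\le\mu^{-C}|v_1-v_2|. \tag{17}
$$

Note that $-X(t_0)$ is of order $\log(1/\mu)$.

*Step 4. A departing kink keeps its velocity forever.* Suppose that $\vec\phi(0)-\vec K_{v,Y_0}$ is negligible, with $v\in I$ and $Y_0\ge c/\mu$. We show that the transmission estimate of Theorem 2 holds for all $t\ge0$.

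As usual (see [15]), write $\vec\phi=\vec K_{v,Y}+\vec u$. Here $\phi=k+u$, $k=K(\gamma(\cdot-Y))$, and $Y(t)$ is fixed by $\langle u,k_x\rangle=0$. Differentiating this condition gives $|\dot Y-v|\le C\|\vec u\|$. We work on the maximal interval on which $\|\vec u\|\le\epsilon^3$. There $\dot Y\ge v/2$.

Let $P=-\int\phi_t\phi_x$, so that $\dot P=-\epsilon\int U'W(\phi)$. Put

$$
H=E-vP-\frac M\gamma=\tfrac12\|\phi_t+v\phi_x\|^2+\int\Big(\frac{\phi_x^2}{2\gamma^2}+W(\phi)\Big)-\frac M\gamma+\epsilon\int UW(\phi).
$$

Expand about $k$, use the spectrum of $L$, and split the integrals that contain $U$ or $U'$ at $x=Y/2$. This gives

$$
c\|\vec u\|^2\le H\le C\big(\|\vec u\|^2+e^{-\beta Y/2}\big),\qquad\dot H\le C\mu^3\big(H+e^{-\beta Y/2}\big). \tag{18}
$$

So $\vec u$ stays negligible up to a time $t_1=c\mu^{-4}$, and $Y(t_1)\ge c\mu^{-3}$.

For later times we use the fact that the barrier repels radiation. The virial functional and the treatment of its cubic term are adapted from Kowalczyk, Martel and Muñoz [16]. Since $\int|xU'|=\int U>0$, averaging the inequality $w(x)^2\le2w(x')^2+2|x-x'|\,\|w_x\|^2$ gives

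$$
\int\frac{w^2}{\cosh^2x}\le C_U\Big(\|w_x\|^2+\int|xU'|w^2\Big). \tag{19}
$$

Let $\nu=\epsilon/C_U$ and $\zeta=\mathrm{const}\cdot\cosh^{-\nu}x$. Let $\chi=\int_0^x\zeta^2$, with the constant chosen so that $\chi(\infty)=1$. With $y=\phi+1$, define

$$
J=-\int\chi\phi_t\phi_x-\tfrac12\int\chi'y\phi_t .
$$

The field equation gives $\dot J=\mathcal D[y]$, where

$$
\mathcal D[y]=\int\Big(\chi'y_x^2-\tfrac14\chi'''y^2\Big)-\frac\epsilon2\int\chi U'y^2(2-y)^2+\int\chi'\Lambda\big(\tfrac12y^4-y^3\big).
$$

We have $y=u+(k+1)$. On $x\le Y/2$, the functions $k+1$ and $k_x$ are $O(e^{-Y})$ in $L^1\cap L^\infty$. On $x\ge Y/2$, the weights $\chi'$ and $\chi'''$ are $O(e^{-\nu Y})$ in $L^1\cap L^\infty$. The supremum of $1-\chi$ and the mass of $|U'|$ there are also $O(e^{-\nu Y})$. Hence

$$
\mathcal D[y]=\mathcal D[u]+O(e^{-\nu Y}),\qquad J-P=O\big(\|\vec u\|^2+e^{-\nu Y}\big). \tag{20}
$$

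We claim that $\mathcal D[u]\ge0$. Put $w=\zeta u$. The first integral in $\mathcal D[u]$ equals

$$
\|w_x\|^2+\tfrac12\int(\log\zeta)''w^2=\|w_x\|^2-\frac\nu2\int\frac{w^2}{\cosh^2x}.
$$

The second term is at least $\epsilon\int|xU'|w^2$, because $\chi U'\le0$ and $|\chi|\ge|x|\zeta^2$. By (19) these two contributions add up to at least $\frac12\|w_x\|^2$.

For the cubic term let $Z=\int\zeta^2|u|^3=\int\zeta^{-1}|w|^3$. Since $(\zeta^{-1}\tanh x)'\ge\nu\zeta^{-1}$, integration by parts gives

$$
\nu Z\le3\int\zeta^{-1}w^2|w_x|\le3\|w_x\|\,\|u\|_\infty^{1/2}Z^{1/2}.
$$

Thus $Z\le9\nu^{-2}\|u\|_\infty\|w_x\|^2\le C\epsilon\|w_x\|^2$. The quartic term is nonnegative, and the claim follows.

The time derivative of $H-v(J-P)=E-vJ-M/\gamma$ is therefore at most $Cve^{-\nu Y}$. Integrating from $t_1$, and using (18) and (20), we find

$$
\|\vec u(t)\|^2\le C\|\vec u(t_1)\|^2+C\nu^{-1}e^{-\nu Y(t_1)} .
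$$

This is negligible, since $\nu Y(t_1)\ge c/\mu$. The bound $\epsilon^3$ is never reached, so the estimate holds for all time. Kinks that depart to the left are covered by symmetry.

*Step 5. Motion near the top.* Here we use invariant cones, as in the theory of center-stable manifolds [17]. The operator $L_S=-\partial_x^2+\Lambda W''(S)$ equals $L+O(\epsilon)$. It has one simple eigenvalue of size $O(\epsilon)$, and the rest of its spectrum lies above $2$. By (2) and (3), its quadratic form satisfies

$$
\langle L_SS',S'\rangle=-\epsilon\int U'W'(S)S'=\epsilon B''(0)+O(\epsilon^2)\le-c\epsilon .
$$

So the eigenvalue is $-\kappa^2$, with $c\mu\le\kappa\le C\mu$. Its normalized eigenfunction $\xi$ is even.

For a pair $z=(a\xi+f,\ \dot a\xi+f_t)$ with $f,f_t\perp\xi$, define

$$
\alpha=\frac{\dot a+\kappa a}{\sqrt2},\qquad\alpha_-=\frac{\dot a-\kappa a}{\sqrt2},\qquad n^2=\alpha_-^2+\|f_t\|^2+\langle L_Sf,f\rangle,\qquad|z|^2=\alpha^2+n^2 .
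$$

Then $c\mu\|z\|\le|z|\le C\|z\|$. Let $\mathcal B$ be the ball $|\vec\phi-(S,0)|<\mu^4$. If $z$ is the difference of two solutions in $\mathcal B$, their nonlinear terms differ by at most $C\mu^3\|z\|\le C\epsilon|z|$. Hence

$$
|\dot\alpha-\kappa\alpha|+|\dot\alpha_-+\kappa\alpha_-|\le C\epsilon|z|,\qquad\dot n\le C\epsilon|z| . \tag{21}
$$

While both solutions are in $\mathcal B$, it follows that $z$ cannot leave the cone $|\alpha|>n$. Inside the cone $|\alpha|$ grows exponentially, at a rate between $\kappa/2$ and $2\kappa$. Outside it, the exponential growth rate of $n$ is at most $C\epsilon$.

Now let $z=\vec\phi-(S,0)$, and suppose that $|z(T)|\le\sigma$ with $\sigma$ negligible. In $\mathcal B$,

$$
2(E-E_*)=2\alpha\alpha_-+n^2-\alpha_-^2+O(\mu|z|^2), \tag{22}
$$

so $|E-E_*|\le C\sigma^2$. Let $m$ be the maximum of $|z|$ over an interval $[T,T']$ on which the solution is in $\mathcal B$ and outside the cone. By (21), $|\alpha_-|\le\sigma+C\mu m$ there. Then (22) and $|z|^2\le2n^2$ give $m^2\le C(\sigma^2+\sigma m+\mu m^2)$. Thus $m\le C_2\sigma$ for a constant $C_2$, however long the interval is. There are only two possibilities:

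- The solution never enters the cone, and $|z|\le C_2\sigma$ for all $t\ge T$. It is trapped.
- It is in the cone at $T$, or enters it later, with $|z|\le C_2\sigma$. Then $|\alpha|$ grows to $\mu^4/2$ while the solution stays in $\mathcal B$. We call that instant the *exit*, and the sign of $\alpha$ the *exit sign*.

Two such solutions with the same exit sign are negligibly close at their exits. To see this, shift both exits to $t=0$ and define $\tau$ by $\frac12\mu^4e^{-2\kappa\tau}=C_2\sigma$. Then $\kappa\tau\ge c/\mu$. Both solutions are in the cone on $(-\tau,0]$, so both have $|z(-\tau)|\le\mu^4e^{-\kappa\tau/2}$. Their difference has $\alpha(0)=0$, so it lies outside the cone throughout $[-\tau,0]$. Its size at $t=0$ is therefore at most $2\mu^4e^{(C\epsilon-\kappa/2)\tau}$, which is negligible.

*Step 6. The outcome for each velocity.* Suppose first that $|v-v_*|\ge e^{-\theta/\mu}$, where $\theta<c_0$ is a small constant. By (11), $g(0)$ has the sign of $v-v_*$, and $|g(0)|\ge c\mu e^{-\theta/\mu}$. By (12), $X$ reaches $\pm\theta/\mu$, moving outward, within a time $C\theta/\epsilon$ after $t_0$. Fix $\theta$ so small that (14) and (17) keep $\vec\phi^v-\vec\psi$ negligible until then. At that moment $\vec\psi-\vec K_{\pm v,X}$ is negligible by (9). Step 4 gives transmission if $v>v_*$ and reflection if $v<v_*$.

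It remains to treat the interval $I_0=\{|v-v_*|\le e^{-\theta/\mu}\}$. For $v\in I_0$, (17) shows that $\vec\phi^v(t_0)-\vec\psi_*(t_0)$ is negligible. Let $T_0$ and $T_1$ be the first times at which $X_*=-\mu^5$ and $X_*=-e^{-\theta_1/\mu}$, where $\theta_1<c_0/2$. By (13),

$$
T_0-t_0\le C\mu^{-1}\log(1/\mu),\qquad T_1-t_0\le C\theta_1/\epsilon . \tag{23}
$$

Fix $\theta_1$ small. By (14), every $\vec\phi^v$ with $v\in I_0$ is negligibly close to $\vec\psi_*$ on $[t_0,T_1]$. It therefore lies in $\mathcal B$ on $[T_0,T_1]$, and is negligibly close to $(S,0)$ at $T_1$. By Step 5 it is either trapped or exits.

To follow an exiting solution, compare it with the time reversed solution $\phi^{v_*}(-t)$. The latter is negligibly close to $(S,0)$ at $-T_1$ and is outside $\mathcal B$ at $-t_0$. So it exits in between, at a moment when $X_*\le-c\mu^4$. Choose the sign of $\xi$ so that its exit sign is negative.

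If $\phi^v$ has negative exit sign, Step 5 places it at its exit negligibly close to the time reversal of $\psi_*$. By (13), that approximate solution reaches $X_*=-\theta_2/\mu$ within a time $C\theta_2/\epsilon$. For $\theta_2$ small and fixed, (14) and Step 4 show that $\phi^v$ is reflected. The speed $v_*$ may be replaced by $v$ in the estimate, since their difference is negligible. The symmetry $\phi\to-\phi(t,-x)$ fixes $S$ and reverses $\alpha$. A positive exit sign therefore gives transmission.

*Step 7. Exactly one velocity is trapped.* Suppose that $v_1,v_2\in I_0$ are both trapped, and put $z=\vec\phi^{v_1}-\vec\phi^{v_2}$. By (14), (17) and (23),

$$
\|z(T_0)\|\le\mu^{-C}|v_1-v_2|.
$$

Both solutions stay in $\mathcal B$ for all $t\ge T_0$. So $z$ never enters the cone, where it would grow without bound. Since $\epsilon(T_1-T_0)$ is bounded, (21) gives $\|z(T_1)\|\le\mu^{-C}|v_1-v_2|$. At $T_1$ both solutions are negligibly close to a critical point of the energy. Their energies are $M\gamma(v_1)$ and $M\gamma(v_2)$, so

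$$
c\mu|v_1-v_2|\le M|\gamma(v_1)-\gamma(v_2)|\le e^{-c/\mu}\|z(T_1)\|\le e^{-c/\mu}\mu^{-C}|v_1-v_2| .
$$

Hence $v_1=v_2$.

The ball and the two halves of the cone are open. By continuous dependence, the velocities with a given exit sign form an open subset of $I_0$. The lower end of $I_0$ is reflected and the upper end is transmitted, so by connectedness some $v_c\in I_0$ is trapped. It is the only one. Connectedness of the two remaining intervals shows that every $v<v_c$ is reflected and every $v>v_c$ is transmitted.

Finally, $\phi(t,0)$ changes sign for a transmitted kink. Theorem 1 then gives $v\ge v_*$ for every $v>v_c$, which completes the proof of (4). ∎

The proof also accounts for the time delay reported in [2]. Take $v\in I$ with $v\ge v_*+e^{-\theta/\mu}$, and put $\ell=\theta/\mu$. By Step 6 the field is negligibly close to a kink centered at $\ell$ when $X(t)=\ell$. By convexity, (9) and $\int B=\frac M2\int U$, this happens later than for a free kink by

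$$
\int_{-\infty}^{\ell}\Big(\frac1{\sqrt g}-\frac1v\Big)dX\ \ge\ \frac1{2v^3}\int_{-\infty}^{\ell}(v^2-g)\,dX=\frac{\epsilon}{2v^3}\Big(\int U+O(\epsilon)\Big)>0 .
$$

Theorem 1 holds for barriers of any height, but Theorem 2 requires a weak barrier and velocities of order $\sqrt\epsilon$. We have not estimated $\epsilon_0$, and we do not claim that it reaches the values of order one simulated in [2]. We have also not shown that $v_c$ is strictly larger than $v_*$, which would require a lower bound on the radiation. For attractive and mixed impurities the sign used in Step 4 is lost, and the long time problem is left open.
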